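\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title[The Ising partition function without degree bounds]
{The Ising Partition Function:\\ Deterministic Approximation without Degree Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic fully polynomial time approximation scheme (FPTAS)
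for the ferromagnetic Ising partition function on \emph{all} graphs, with
arbitrary edge-dependent interactions, at every fixed complex vertex
activity $\lambda$ with $|\lambda|\ne1$. Liu, Sinclair and Srivastava
obtained such a scheme for graphs of bounded degree; on general graphs their
algorithm takes quasi-polynomial time. Our result extends to the entire
Lee-Yang range of the Ising model on hypergraphs, with no bound on either
the degrees or the edge sizes.

For the zero-field case $\lambda=1$ we prove a quantitative Lee-Yang
theorem: a ferromagnet of susceptibility $\chi$ has no zeros on an arc of
length $\Omega(\chi^{-2})$ around $\lambda=1$. This gives an FPTAS at zero
field for every family of ferromagnets of bounded susceptibility. For
unrestricted ferromagnets at zero field we obtain only a factor
$\exp(O(n/\log n))$ in polynomial time, and the existence of an FPTAS
remains open.
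\end{abstract}
\maketitle

\section{Introduction}

The Ising model describes a system of spins in $\{+,-\}$ placed at the
vertices of a graph $G=(V,E)$ and interacting along its edges. Identify a
configuration with its set $S$ of $+$ vertices, and let $\partial S$ be the
set of edges with exactly one end in $S$. Given \emph{edge activities}
$\beta_e$ and a \emph{vertex activity} $\lambda$, the \emph{partition
function} is
\begin{equation}\label{eq:ising}
 Z_G(\lambda)=\sum_{S\subseteq V}\lambda^{|S|}\prod_{e\in\partial S}\beta_e .
\end{equation}
The model is \emph{ferromagnetic} if every $\beta_e$ lies in $[0,1]$, and it
has \emph{zero field} if $\lambda=1$. One may also give each vertex its own
activity, replacing $\lambda^{|S|}$ by $\prod_{v\in S}\lambda_v$.

Exact evaluation of \eqref{eq:ising} is \#P-hard, so one asks for an
\emph{$\eps$-approximation}: a number $\widehat Z$ with
$|\widehat Z-Z|\le\eps|Z|$. Throughout, $n=|V|\ge2$ and $\eps\in(0,1/2)$,
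numerical inputs have rational real and imaginary parts, and $L\ge n$ is the
length of the input. An \emph{FPTAS} is a deterministic algorithm that finds
an $\eps$-approximation in time $\poly(L/\eps)$.

Jerrum and Sinclair~\cite{JS} gave a randomized polynomial time scheme for
all ferromagnets and all $\lambda>0$. Liu, Sinclair and
Srivastava~\cite{LSS} found a deterministic algorithm for every complex
$\lambda$ off the unit circle. For $|\lambda|\le1-\delta$ it runs in time
$(n/\eps)^{O(\delta^{-1}\log\Delta)}$ on graphs of maximum degree $\Delta$,
and so it is an FPTAS only when $\Delta$ is bounded. Our first result
removes $\Delta$ from the exponent.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given any graph, edge activities
$\beta_e\in[-1,1]$, a number $\delta\in(0,1)$ and complex vertex activities
with $|\lambda_v|\le1-\delta$, computes an $\eps$-approximation of the Ising
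partition function in time
\[
 (n/\eps)^{O(1/\delta)}\poly(L).
\]
The implied constants are absolute. In particular, for every fixed $\lambda$
with $|\lambda|\neq1$ there is an FPTAS for $Z_G(\lambda)$ on all graphs,
with the edge activities given as part of the input.
\end{theorem}

\begin{remarks}
(i) Buys, Galanis, Patel and Regts~\cite[Theorem 1(a)]{BGPR} proved that
approximation is \#P-hard when $0<\beta\le1-2/\Delta$, $|\lambda|=1$ and
$\lambda\ne\pm1$. Together with Theorem~\ref{thm:main}, this classifies the
problem on general graphs for all $\beta\in(0,1)$ and $\lambda\ne\pm1$: it
has an FPTAS if $|\lambda|\neq1$, and is \#P-hard otherwise.
(ii) For non-real $\lambda$, we do not know of even a randomized polynomial
time algorithm in the literature that covers this range.
\end{remarks}

As in~\cite{LSS}, we start from Barvinok's method~\cite{Bar}. By the
Lee-Yang theorem~\cite{LY}, $Z_G$ has no zeros in the open unit disk, so it
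is enough to find the Taylor coefficients of $\log Z_G$ of order
$k=O(\log(n/\eps))$. In~\cite{LSS}, following Patel and Regts~\cite{PR},
these are computed exactly by listing $n\Delta^{O(k)}$ connected sets. We
compute them only approximately. We write each coefficient as a sum over
trees, build the trees by dynamic programming, and after every step replace
the current collection of partial trees by a short, deterministically chosen
sample.

Compression of this kind was recently brought into approximate counting by
Yin and Zhang~\cite{YZ}, whose work is the closest to ours. Their basic
algorithm assumes that the total interaction at each vertex is small; for a
ferromagnet their condition forces $\sum_{e\ni v}(1-\beta_e)\le1/50$. In
Theorem~\ref{thm:main} this sum is unrestricted. The main difficulty comes
from dense clusters of about $\log n$ vertices. Such a cluster contributes
to the coefficients we need, yet the total weight of its spanning trees can
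be superpolynomial, which ruins the accuracy of any short sample. We deal
with this by splitting the edges into sparse \emph{layers} and expanding
along minimum spanning forests. A tree can then use an edge in a high layer
only at the price of many closed edges in the lower layers. This confines
the expansion to trees of polynomial total weight, and their remaining
interaction is a Gaussian kernel, which can be compressed however strong the
couplings are.

The same algorithm handles higher order interactions. On a hypergraph,
$Z_G$ is defined by \eqref{eq:ising}, with $\partial S$ the set of
hyperedges that meet both $S$ and its complement. It is shown
in~\cite[Corollary 4.5]{LSS} that all zeros of $Z_G$ lie on the unit circle
if $|\beta_e|\le1$ for edges of size two and
\begin{equation}\label{eq:range}
 -\frac1{2^{r-1}-1}\le\beta_e\le
 \frac1{2^{r-1}\cos^{r-1}\bigl(\frac{\pi}{r-1}\bigr)+1}
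 \qquad\text{for edges of size }r\ge3 .
\end{equation}
That paper also shows that this range is optimal, and gives an FPTAS when
both the degrees and the edge sizes are bounded. We need neither bound.

\begin{theorem}\label{thm:hyper}
For any hypergraph with edge activities in the above range, and any
$|\lambda|\le1-\delta$, an $\eps$-approximation of $Z_G(\lambda)$ can be
computed deterministically in time $(n/\eps)^{O(1/\delta)}\poly(L)$, with
absolute implied constants. Hence there is an FPTAS on all hypergraphs for
every fixed $\lambda$ with $|\lambda|\ne1$.
\end{theorem}

More generally, a \emph{factor} with \emph{scope} $g\subseteq V$ is a
function $\varphi_g\colon2^g\to\C$ with $\varphi_g(\emptyset)=1$. We call it
a \emph{Lee-Yang factor} if
$\sum_{T\subseteq g}\varphi_g(T)\prod_{v\in T}z_v\neq0$ whenever all
$|z_v|<1$.

\begin{theorem}\label{thm:general}
Fix a finite family of Lee-Yang factors and a number $\lambda$ with
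$|\lambda|<1$. There is an FPTAS for
$\sum_{S\subseteq V}\lambda^{|S|}\prod_g\varphi_g(S\cap g)$ on all
hypergraphs whose hyperedges $g$ carry factors from the family.
\end{theorem}

The symmetric factors of Suzuki and Fisher~\cite{SF} are Lee-Yang factors,
and for them flipping all spins takes care of $|\lambda|>1$. So for finite
families the degree bound can be dropped from~\cite[Theorem 1.4]{LSS} as
well.

The natural remaining goal is an FPTAS for all ferromagnets at $\lambda=1$.
We do not reach it, but we obtain one whenever the susceptibility is
bounded. For a ferromagnet on a simple graph, regard the spins as
$\sigma_v\in\{\pm1\}$, write $\av{\cdot}$ for expectation in the zero-field
Gibbs distribution, and put
\[
 t_e=\frac{1-\beta_e}{1+\beta_e},\qquad
 d=1+\max_v\sum_{e\ni v}t_e,\qquad
 \chi=\max_v\sum_{u\in V}\av{\sigma_u\sigma_v}.
\]
We call $\chi$ the \emph{susceptibility}. Griffiths'
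inequalities~\cite{Gri} say that each $\av{\sigma_u\sigma_v}$ is
non-negative and non-decreasing in every $t_e$. In particular
$\av{\sigma_u\sigma_v}\ge t_{uv}$, so $d\le\chi$. The ingredient we need is
the following quantitative Lee-Yang theorem.

\begin{theorem}\label{thm:gap}
For every ferromagnet, all zeros $e^{i\theta}$, $\theta\in(-\pi,\pi]$, of
$Z_G$ satisfy
\[
 |\theta|>\frac1{4\sqrt{d\chi^3}}\ge\frac1{4\chi^2}.
\]
\end{theorem}

\begin{theorem}\label{thm:zero}
For any ferromagnet, one can deterministically compute
\begin{enumerate}
\item[(i)] an $\eps$-approximation of $Z_G(1)$ in time
$(n/\eps)^{O(\sqrt{d\chi_0^3})}\poly(L)$, given a bound $\chi_0\ge\chi$;
\item[(ii)] $\log Z_G(1)$ to within $O(n/m)$ in time $2^{O(m)}\poly(L)$,
for any given integer $m\ge2$.
\end{enumerate}
\end{theorem}

\begin{remarks}
(i) If $(\Delta-1)t_e\le1-\delta$ for all $e$, where $\Delta\ge3$, then
$\chi=O(1/\delta)$ by Fisher's self-avoiding walk bound~\cite{Fis}. Thus
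part~(i) contains the ferromagnetic case of the zero-field result
of~\cite{YZ}, which is confined to this regime. It also covers finite pieces
of any translation-invariant ferromagnet with summable couplings on a
lattice, even of infinite range, at every temperature above the true
critical one, since the susceptibility is finite there~\cite{ABF}.
(ii) With $m$ of order $\log n$, part~(ii) approximates $Z_G(1)$ within a
factor $\exp(O(n/\log n))$ in polynomial time on all ferromagnets.
\end{remarks}

Section~\ref{sec:taylor} reduces all the algorithmic statements to the
approximation of Taylor coefficients. Section~\ref{sec:coeff} gives the
algorithm for these coefficients and deduces the algorithmic theorems.
Section~\ref{sec:gap}, which can be read on its own, proves
Theorem~\ref{thm:gap}.

\subsection{Related work}
For bounded degree graphs, Shao and Shi~\cite{SS} gave a second FPTAS in the
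Lee-Yang region, based on Weitz's algorithm, and Li and Yang~\cite{LiY}
recorded the extension of~\cite{LSS} to non-uniform vertex activities. For
unbounded degrees, Yin and Zhang~\cite{YZ} combine their compression
algorithm with zero-freeness to treat the hard-core and zero-field Ising
models strictly inside the tree uniqueness regime, as well as colorings.
Kudria, Luo and Majid~\cite{KLM} obtained a deterministic $\exp(o(n))$
approximation for the permanent, analogous to
Theorem~\ref{thm:zero}(ii). The existence of a zero-field FPTAS is listed as
open in~\cite{BGPR}, and in~\cite{Miao} even for bounded degree graphs at
the tree uniqueness threshold.

Zero-free arcs around $\lambda=1$ were found by Peters and Regts~\cite{PeR}
in the tree uniqueness regime. Jiang and Newman~\cite{JN}, using work of
Ott~\cite{Ott}, obtained one for the nearest-neighbor lattice model above
its critical temperature. For fixed $\Delta$ and $\beta$, an FPTAS under
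bounded susceptibility can also be derived from the coupling independence
method of~\cite{CFGZZ} and the inequality of Ding, Song and Sun~\cite{DSS}.

Several classical ideas enter our proofs. The expansion in
Section~\ref{sec:coeff} combines a percolation representation in the spirit
of Fortuin and Kasteleyn~\cite{FK}, resummation along minimum spanning trees
(see, e.g.,~\cite{PY}), and the polymer recursion of Gruber and
Kunz~\cite{GK}. The layers are a weighted variant of the forest
decomposition of Nagamochi and Ibaraki~\cite{NI}. Section~\ref{sec:gap}
combines a form of Aizenman's random walk expansion~\cite{Aiz} with
Shlosman's theorem on the signs of cumulants~\cite{Shl}.

\section{From Taylor coefficients to the partition function}\label{sec:taylor}

Let $Z$ be a polynomial of degree at most $n$ with $Z(0)=1$ and zeros $r_j$.
Define $c_k$ by
\begin{equation}\label{eq:ck}
 \frac{\lambda Z'(\lambda)}{Z(\lambda)}=\sum_{k\ge1}c_k\lambda^k,
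 \qquad\text{so that}\qquad
 c_k=-\sum_j r_j^{-k},\qquad
 \log Z(\lambda)=\sum_{k\ge1}\frac{c_k}k\lambda^k .
\end{equation}
We call a class of such polynomials \emph{tractable} if $c_k$ can be
computed deterministically to additive error $\eta\in(0,1)$ in time
$(2^kL/\eta)^{O(1)}$. An estimate of $\log Z$ to within $\eps/4$ yields an
$\eps$-approximation of $Z$. The first lemma is Barvinok's truncation
argument~\cite{Bar}.

\begin{lemma}\label{lem:disk}
If $Z$ belongs to a tractable class and has no zeros in the open unit disk,
then for $|\lambda|\le1-\delta$ an $\eps$-approximation of $Z(\lambda)$ can
be computed in time $(n/\eps)^{O(1/\delta)}\poly(L)$.
\end{lemma}
\begin{proof}
Let $m=\lceil\delta^{-1}\log(8n/\eps)\rceil$. As $|c_k|\le n$, the terms of
$\log Z(\lambda)$ with $k>m$ contribute at most
$ne^{-\delta m}/(\delta m)\le\eps/8$. Compute $c_1,\dots,c_m$ to within
$\eps/(8m)$ each.
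\end{proof}

At $\lambda=1$ we use other linear combinations of the same coefficients.

\begin{lemma}\label{lem:circle}
Suppose $Z$ belongs to a tractable class, has non-negative coefficients, and
has $n$ zeros $e^{i\theta_j}$, with $\theta_j\in(-\pi,\pi]$.
\begin{enumerate}
\item[(i)] Given $a\in(0,1]$ with $|\theta_j|\ge2a$ for all $j$, an
$\eps$-approximation of $Z(1)$ can be computed in time
$(n/\eps)^{O(1/a)}\poly(L)$.
\item[(ii)] For $m\geq2$, $\log Z(1)$ can be computed to within $O(n/m)$ in
time $2^{O(m)}\poly(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $c_k=-\sum_j\cos k\theta_j$.

(i) Put $r=(2-a)/(2+a)\le1-a/2$. Since $2-2\cos\theta_j\ge a^2$, there are
real $\psi_j$ with
\[
 \cos\psi_j=\frac{a^2+4\cos\theta_j}{4-a^2},
 \qquad\text{and then}\qquad
 |1-e^{i\theta_j}|=\Bigl(1+\frac a2\Bigr)|1-re^{i\psi_j}| .
\]
Therefore
\[
 \log Z(1)=n\log\Bigl(1+\frac a2\Bigr)
 -\sum_{k\ge1}\frac{r^k}k\sum_j\cos k\psi_j .
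\]
As before, we may stop at $m=O(a^{-1}\log(n/\eps))$. By the Chebyshev
recurrence, $\cos k\psi_j$ is a linear combination of
$1,\cos\theta_j,\dots,\cos k\theta_j$ whose coefficients do not depend on
$j$ and have absolute sum at most $4^k$. So it suffices to know
$c_1,\dots,c_m$ to within $\eps4^{-m}/(8m)$.

(ii) Put $r=1-1/m$. Since $r^nZ(1)\le Z(r)\le Z(1)$, it is enough to
estimate $\log Z(r)$. We output $\sum_{k<m}(1-k/m)c_kr^k/k$, computed to
within $1/m$. This sum differs from $\log Z(r)$ by
\[
 \sum_{k\ge1}a_kc_k=\frac n{2m}-\frac12\sum_jA(\theta_j),
 \qquad\text{where}\quad a_k=\frac{r^{|k|}}{\max(|k|,m)},\quad
 A(\theta)=\sum_{k\in\mathbb Z}a_ke^{ik\theta}.
\]
We have $\sum_ka_k\le2$. The sequence $a_k$ is even, is convex on $[0,m]$
and on $[m,\infty)$, and has first differences $O(m^{-2})$. Hence its second
differences have absolute sum $O(m^{-2})$, and
$|1-e^{i\theta}|^2|A(\theta)|=O(m^{-2})$. It follows that
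\[
 |A(\theta)|=O\Bigl(\frac1{1+m^2|1-e^{i\theta}|^2}\Bigr)
 =O\Bigl(\frac{P_r(\theta)}m\Bigr),
 \qquad P_r(\theta)=\frac{1-r^2}{|1-re^{i\theta}|^2}.
\]
Finally, $\sum_jP_r(\theta_j)=n-2rZ'(r)/Z(r)\le n$.
\end{proof}

\section{Computing coefficients via diagrams}\label{sec:coeff}

We work with a class of systems that covers all our applications.

\begin{definition}
Let $0<\rho<1$. A factor $\varphi_g$ is \emph{$\rho$-stiff} if
$|\varphi_g(g)|\le1$ and $|\varphi_g(T)|\le\rho^{|g|}$ for all
$\emptyset\ne T\subsetneq g$. A \emph{$\rho$-system} consists of a loopless
multigraph $(V,E)$ with activities $\beta_e\in[0,1]$, together with a list
of $\rho$-stiff factors whose values can be computed in polynomial time. Its
partition function is $Z(\lambda)=\sum_{S\subseteq V}W(S)\lambda^{|S|}$,
where
\[
 W(S)=\varphi(S)\prod_{e\in\partial S}\beta_e,\qquad
 \varphi(S)=\prod_g\varphi_g(S\cap g).
\]
\end{definition}

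A vertex activity of modulus at most one is a stiff factor with $|g|=1$.
The goal of this section is the following theorem, which makes no assumption
about zeros.

\begin{theorem}\label{thm:coeff}
For each fixed $\rho<1$, the partition functions of $\rho$-systems form a
tractable class.
\end{theorem}

In Sections~\ref{sec:layers}--\ref{sec:dp}, constants may depend on $\rho$.
We write $p_e=1-\beta_e^2$ and $p(F)=\sum_{e\in F}p_e$, we let $F[S]$ be the
set of edges of $F$ with both ends in $S$, and we take $0^0=1$.

\subsection{Layers and polymers}\label{sec:layers}

\begin{lemma}\label{lem:layers}
In polynomial time one can partition $E$ into layers $E_0,E_1,\dots$ such
that, with $\ell(e)$ denoting the index of the layer containing $e$,
\begin{enumerate}
\item[(i)] $p(E_i\cap\partial X)\ge1$ whenever $X\subseteq V$,
$e\in\partial X$ and $i<\ell(e)$;
\item[(ii)] $p(E_i[S])\le2(|S|-1)$ for every $i$ and every non-empty
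$S\subseteq V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the edges one at a time. Put each in the first layer in which the
minimum cut between its ends, with capacities $p$, is currently less than
$1$. This ensures (i). We prove (ii) by induction on $|S|$. If $E_i[S]$ is
non-empty, let $e$ be its last edge to be inserted, and let $X$ be a cut of
capacity less than $1$ that separated the ends of $e$ in $E_i$ just before
the insertion. Then $p(E_i[S]\cap\partial X)<1+p_e\le2$. Adding the bounds
for $S\cap X$ and $S\setminus X$ gives the claim.
\end{proof}

From now on $E$ is totally ordered, with lower layers first.

Let $H$ be the graph on $V$ in which two vertices are adjacent if they lie
in the scope of a common stiff factor. For $A\subseteq V$, let $N(A)$ be the
set of $H$-neighbors of $A$ outside $A$, and let $A^+=A\cup N(A)$. Two sets
$A,A'$ are \emph{compatible} if $A^+\cap A'=\emptyset$; this relation is
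symmetric. An \emph{atom} is a non-empty set that is connected in $H$. (For
Theorem~\ref{thm:main}, $H$ has no edges and atoms are single vertices.)
Every $S$ is a union of pairwise compatible atoms in a unique way, and
$\varphi$ is multiplicative over them. Each vertex of $N(A)$ lies in a scope
that meets $A$ without being contained in it, so
\begin{equation}\label{eq:atom}
 |\varphi(A)|\le\rho^{|N(A)|}.
\end{equation}

A \emph{polymer} $P$ is a tree whose nodes are pairwise compatible atoms and
whose edges are edges of $E$ joining the corresponding atoms. Let $V(P)$ be
the union of its atoms. For $f\in E$, let $P_{\le f}$ be the forest obtained
by keeping only the edges $e\le f$ of $P$; we identify each of its
components with a subset of $V$. Define
\begin{equation}\label{eq:psi}
 \Psi(P)=\prod_{f\in E}\ \prod_{\substack{X\text{ component of }P_{\le f}\\
 f\in\partial X}}\beta_f,
 \qquad
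 w(P)=\Psi(P)\prod_{e\in P}p_e\prod_{A\in P}\varphi(A).
\end{equation}

\begin{lemma}\label{lem:polymer}
For every $S\subseteq V$ we have $W(S)=\sum\prod_iw(P_i)$, where the sum is
over sets of polymers $\{P_i\}$ whose vertex sets are pairwise compatible
and have union $S$.
\end{lemma}
\begin{proof}
Consider the multigraph whose nodes are the atoms of $S$ and whose edges are
the edges of $E$ between distinct atoms. Declare each edge $e$ open
independently with probability $p_e$. Scan the open edges in order, keeping
each one that does not create a cycle. The outcome is a given forest $T$
exactly when all edges of $T$ are open and every edge $f$ joining two
different components of $T_{\le f}$ is closed. Hence
\[
 1=\sum_T\ \prod_{e\in T}p_e
 \prod_{f\text{ joining two components of }T_{\le f}}\beta_f^2 .
\]
Multiply by $W(S)$. An edge $f$ in the last product lies in the boundary of
exactly two components of $T_{\le f}$, an edge $f\in\partial S$ in that of
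exactly one, and any other edge in that of none. So the term for $T$ becomes
the product of $w(P)$ over the trees $P$ of $T$.
\end{proof}

\subsection{Diagrams}
For $U\subseteq V$ let $Z_U=\sum_{S\subseteq U}W(S)\lambda^{|S|}$, and define
the formal power series $y_v(U)=1-Z_{U\setminus\{v\}}/Z_U$. Then
$\lambda Z'/Z=\sum_vy_v(V)$. By Lemma~\ref{lem:polymer},
\[
 Z_U-Z_{U\setminus\{v\}}
 =\sum_{P:\,v\in V(P)\subseteq U}w(P)\lambda^{|V(P)|}Z_{U\setminus V(P)^+}.
\]
For each $P$, let $u_1,u_2,\dots$ be any listing of $V(P)^+$, with
repetitions allowed. Dividing by $Z_U$ and telescoping, we get
\begin{equation}\label{eq:rec}
 y_v(U)=\sum_{P:\,v\in V(P)\subseteq U}w(P)\lambda^{|V(P)|}
 \prod_i\Bigl(1-y_{u_i}\bigl(U\setminus\{u_1,\dots,u_{i-1}\}\bigr)\Bigr).
\end{equation}
The next definition describes the terms obtained by iterating this identity.

\begin{definition}
An atom $A$ has one \emph{vertex slot} for each $u\in A^+$, whose
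\emph{target} is $u$, and one \emph{edge slot} for each $e\in\partial A$,
whose target is the end of $e$ outside $A$. Fix an order on the slots of
each atom. A \emph{diagram} is a finite rooted tree in which every node
carries an atom, the children of a node occupy distinct slots of its atom,
and the atom of each child contains the target of its slot. It is a diagram
\emph{at $v$} if the root atom contains $v$.

A link from a parent to a child is a \emph{vertex link} or an \emph{edge
link} according to its slot. Deleting the vertex links splits a diagram into
\emph{pieces}. The \emph{size} $|\tau|$ of a diagram $\tau$ is the sum of
$|A|$ over its nodes, and its \emph{mass} $\mu(\tau)$ is the product of
$p_e$ over its edge links.
\end{definition}

Atoms in a diagram may overlap. To impose the constraints in
\eqref{eq:rec}, traverse the diagram depth first, going through all the
slots of each node in order. At a slot, first traverse the subtree in it, if
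there is one; then, if it is a vertex slot, place a \emph{mark} on its
target. The marks placed by the nodes of a piece are erased when the
traversal finally leaves the top node of that piece. The diagram is
\emph{valid} if, in every piece, the atoms at different nodes are
compatible, and no atom contains a vertex that bears a mark at the moment
the piece is first entered. The pieces of a valid diagram are polymers. Put
\[
 \Phi(\tau)=(-1)^{\#\text{vertex links}}
 \prod_{\text{nodes}}\varphi(A)\prod_{\text{pieces}}\Psi(P)
\]
if $\tau$ is valid, and $\Phi(\tau)=0$ otherwise.

\begin{lemma}\label{lem:expand}
$\displaystyle c_k=\sum_{v\in V}\ \sum_{\tau\text{ at }v,\ |\tau|=k}
\mu(\tau)\Phi(\tau)$.
\end{lemma}
\begin{proof}
Define $\Phi_U$ in the same way as $\Phi$, but with $V\setminus U$ marked
throughout. We show by induction on $k$ that the coefficient of $\lambda^k$
in $y_v(U)$ is the sum of $\mu\Phi_U$ over diagrams at $v$ of size $k$.
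Rooting a polymer at the atom containing $v$ gives a bijection between the
polymers in \eqref{eq:rec} and the valid root pieces. For each of them, let
$u_1,u_2,\dots$ be the targets of its vertex slots in order of traversal.
When the $i$th of these slots is reached, the unmarked vertices are exactly
those of $U\setminus\{u_1,\dots,u_{i-1}\}$. In the $i$th factor of
\eqref{eq:rec}, the term $1$ corresponds to leaving this slot empty. By
induction, the term $-y_{u_i}$ corresponds to filling it with a smaller
diagram. Now take $U=V$ and sum over $v$.
\end{proof}

\subsection{Truncating the expansion}
Fix a rational $\gamma\in(0,1)$ with $\gamma^2\ge\max(\rho,e^{-1/4})$. Put
$q_e=p_e\gamma^{\ell(e)}$ and $q(F)=\sum_{e\in F}q_e$, and define the
non-negative integer
\[
 \cost(\tau)=\sum_{\text{edge links}}\ell(e)
 +\sum_{\text{nodes}}\bigl(|N(A)|+\lfloor q(\partial A)\rfloor\bigr).
\]
The next lemma says that costly diagrams contribute little, while cheap ones
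have small total mass.

\begin{lemma}\label{lem:trunc}
There is a constant $K$ such that
\begin{enumerate}
\item[(i)] $|\Phi(\tau)|\le K^{|\tau|}\gamma^{2\cost(\tau)}$ for every
diagram $\tau$;
\item[(ii)] $\sum_{\tau\text{ at }v,\ |\tau|=k}
\mu(\tau)\gamma^{\cost(\tau)}\le K^k$ for all $v$ and $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume $\tau$ is valid. Let $P$ be a piece, let $C=V(P)$, and put
\[
 \Lambda=\sum_{f\in E}p_f\cdot
 \#\{X\text{ component of }P_{\le f}:f\in\partial X\}.
\]
Since $\beta_f\le e^{-p_f/2}$, we have $\Psi(P)\le e^{-\Lambda/2}$. Clearly
$\Lambda\ge p(\partial C)$, so Lemma~\ref{lem:layers}(ii) gives
\begin{equation}\label{eq:L1}
 \sum_{A\in P}q(\partial A)\le2q(E[C])+p(\partial C)
 \le\frac{4|C|}{1-\gamma}+\Lambda .
\end{equation}

Next fix $i\geq0$, and delete from $P$ the edges $e$ with $\ell(e)>i$. For
each deleted edge $e$, let $X_e$ be the resulting component that contains
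the child end of $e$. These sets are disjoint, and $e\in\partial X_e$. By
Lemma~\ref{lem:layers}(i), $p(E_i\cap\partial X_e)\ge1$. If
$f\in E_i\cap\partial X_e$, then $X_e$ is a union of components of
$P_{\le f}$, and $f$ lies in the boundary of one of them. So the edges
$f\in E_i$ contribute at least $\#\{e\in P:\ell(e)>i\}$ to $\Lambda$.
Summing over $i$ gives
\begin{equation}\label{eq:L2}
 \sum_{e\in P}\ell(e)\le\Lambda .
\end{equation}
From \eqref{eq:L1} and \eqref{eq:L2},
\[
 \Psi(P)\le\exp\Bigl(\frac{|C|}{1-\gamma}
 -\frac14\sum_{e\in P}\ell(e)-\frac14\sum_{A\in P}q(\partial A)\Bigr).
\]
Multiplying over the pieces and using \eqref{eq:atom} proves (i) for any
$K\ge e^{1/(1-\gamma)}$.

(ii) Let $\kappa=\frac12\log(1/\gamma)<1$ and
$z=\kappa\gamma^{3/2}(1-\sqrt\gamma)$. Let $M_h$ be the maximum over $v$ of
$\sum\mu(\tau)\gamma^{\cost(\tau)}z^{|\tau|}$, taken over diagrams at $v$
with at most $h$ levels. Thus $M_0=0$. If $M_h\le\kappa$, then summing over
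the root atom and the contents of its slots gives
\begin{align*}
 M_{h+1}&\le\max_v\sum_{A\ni v}z^{|A|}
 \gamma^{|N(A)|+\lfloor q(\partial A)\rfloor}
 (1+\kappa)^{|A|+|N(A)|}\prod_{e\in\partial A}(1+\kappa q_e)\\
 &\le\gamma^{-1}\max_v\sum_{A\ni v}(\kappa\gamma)^{|A|}\,
 (1-\sqrt\gamma)^{|A|}(\sqrt\gamma)^{|N(A)|}.
\end{align*}
Here we used $1+\kappa s\le\gamma^{-s/2}$ and $\lfloor s\rfloor-s/2\ge-1$
for $s\ge0$. The quantity $(1-\sqrt\gamma)^{|A|}(\sqrt\gamma)^{|N(A)|}$ is
the probability that $A$ is the cluster of $v$ in site percolation on $H$
with density $1-\sqrt\gamma$. These probabilities sum to at most $1$, so
$M_{h+1}\le\kappa$. Hence $M_h<1$ for all $h$, and (ii) holds for any
$K\ge1/z$.
\end{proof}

Given $k$ and $\eta$, choose an integer $B=O(k+\log(n/\eta))$ with
$nK^{2k}\gamma^B\le\eta/2$. By Lemma~\ref{lem:trunc}, discarding the
diagrams of cost greater than $B$ changes the sum in Lemma~\ref{lem:expand}
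by at most $\eta/2$, and the remaining terms satisfy
\begin{equation}\label{eq:mass}
 \sum_v\ \sum_{\tau\text{ at }v,\ |\tau|=k,\ \cost(\tau)\le B}\mu(\tau)
 \le nK^k\gamma^{-B}.
\end{equation}
Only atoms with $|A|\le k$ and $|N(A)|\le B$ now occur. Such an atom can be
grown from any of its vertices by at most $k+B$ decisions on whether to
include the least undecided $H$-neighbor. So there are at most $n2^{k+B}$ of
them, and they can be listed in time $2^{O(k+B)}\poly(L)$.

\subsection{Compressing lists of diagrams}
There are still too many diagrams to list. For $s\le k$ and $b\le B$, define
the \emph{class} $\cD(A,j,s,b)$ to be the set of diagrams of size $s$ and
cost $b$ with root atom $A$ in which all slots of the root after the $j$th
are empty. Let $y$ be a diagram with a distinguished node $o$ that carries
$A$ and has its first $j$ slots empty. For $x\in\cD(A,j,s,b)$, let $y[x]$ be
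obtained by identifying the root of $x$ with $o$. We call $y$ a
\emph{context} for the class if $y[x]$ has size at most $k$ and cost at most
$B$; this condition does not depend on $x$.

A sample from a class must serve for all contexts at once. This is possible
because a diagram interacts with its context through an inner product. Put
$\Gamma=4^{k+B}$.

\begin{lemma}\label{lem:factor}
For each class there are vectors $\va(x)$ and $\vb(y)$ of norm at most
$\Gamma$ in a complex inner product space such that
$\Phi(y[x])=\av{\va(x),\vb(y)}$ for all members $x$ and all contexts $y$.
The inner products $\av{\va(x),\va(x')}$ can be computed exactly in time
$\poly(L,k,B)$.
\end{lemma}
\begin{proof}
Let $P$ be the piece of $y[x]$ containing $o$. Call the nodes of $y$
\emph{outer} and all other nodes \emph{inner}. The traversal handles the
first $j$ slots of $o$, including all inner nodes, in one interval of time.
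Call a mark inner if it is placed during this interval, and outer otherwise.
No outer mark is placed or erased during the interval.

Validity is a conjunction of conditions, each involving two nodes or a node
and a mark. Those involving only inner objects are determined by $x$, and
those involving only outer objects are determined by $y$. The mixed
conditions are as follows.
\begin{enumerate}
\item The inner atoms of $P$ must avoid $(A')^+$ for every outer atom $A'$
of $P$, and must avoid the marks present when $P$ is first entered.
\item The inner atoms not in $P$ belong to pieces entered during the
interval. They must avoid the marks present at the start of the interval.
\item The inner marks that survive the interval are those placed by nodes of
$P$. They must be avoided by all pieces that are first entered after the
interval and before the traversal finally leaves $P$.
\end{enumerate}
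Each of these says that a set determined by $x$ is disjoint from a set
determined by $y$. All six sets lie in the union of $(A')^+$ over the nodes
of $y[x]$, which has at most $k+B$ elements. So the three conditions
together read $I(x)\cap I'(y)=\emptyset$, where $I(x)$ and $I'(y)$ are
subsets of $V\times\{1,2,3\}$ of size at most $3(k+B)$.

Now consider the value of $\Phi$ when $y[x]$ is valid. The sign, the factors
$\varphi$, and the factors $\Psi$ of pieces other than $P$ split into a part
determined by $x$ and a part determined by $y$. In $\Psi(P)$, every
component of $P_{\le f}$ other than that of $o$ is wholly inner or wholly
outer. The component of $o$ is a disjoint union $X_f\cup Y_f$ of an inner
part, determined by $x$, and an outer part, determined by $y$. Fix an
orientation $f=(u,v)$ and put
\[
 \xi_f(x)=\mathbf1[u\in X_f]-\mathbf1[v\in X_f],\qquad
 \xi'_f(y)=\mathbf1[v\in Y_f]-\mathbf1[u\in Y_f].
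\]
These definitions make sense whether or not $y[x]$ is valid. When it is
valid, the indicator of $f\in\partial(X_f\cup Y_f)$ equals
$(\xi_f(x)-\xi'_f(y))^2$. Hence, for all $x$ and $y$,
\begin{equation}\label{eq:split}
 \Phi(y[x])=\alpha(x)\,\alpha'(y)\,\mathbf1[I(x)\cap I'(y)=\emptyset]
 \prod_{f\in E}\beta_f^{(\xi_f(x)-\xi'_f(y))^2},
\end{equation}
where $\alpha$ and $\alpha'$ collect the one-sided factors and validity
conditions and have modulus at most $1$.

For a set $I$, let $\mathbf d(I)$ and $\mathbf d'(I)$ be the vectors indexed
by sets $T\subseteq V\times\{1,2,3\}$ with entries $\mathbf1[T\subseteq I]$
and $(-1)^{|T|}\mathbf1[T\subseteq I]$. They have norm $2^{|I|/2}$, and
$\av{\mathbf d(I),\mathbf d'(I')}=\mathbf1[I\cap I'=\emptyset]$. Next, the
matrix $(\beta_f^{(\xi-\xi')^2})_{\xi,\xi'\in\{-1,0,1\}}$ is positive
semidefinite: it is a Gaussian kernel if $0<\beta_f\le1$, and the identity
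if $\beta_f=0$. So it is the Gram matrix of unit vectors
$\mathbf g_f(\xi)$. By \eqref{eq:split}, we may take
\[
 \va(x)=\alpha(x)\,\mathbf d(I(x))\otimes\bigotimes_f\mathbf g_f(\xi_f(x)),
 \qquad
 \vb(y)=\overline{\alpha'(y)}\,\mathbf d'(I'(y))\otimes
 \bigotimes_f\mathbf g_f(\xi'_f(y)).
\]
These have norm at most $2^{3(k+B)/2}\le\Gamma$, and
\[
 \av{\va(x),\va(x')}=\alpha(x)\overline{\alpha(x')}\,2^{|I(x)\cap I(x')|}
 \prod_f\beta_f^{(\xi_f(x)-\xi_f(x'))^2}.\qedhere
\]
\end{proof}

We choose samples by the greedy form of Maurey's sampling
argument~\cite{Jon}, which is also the routine used in~\cite{YZ}.

\begin{lemma}\label{lem:compress}
Given an explicitly listed probability distribution $\nu$ on a class and an
integer $R\geq1$, one can find members $x_1,\dots,x_R$ of the class such
that, for every context $y$,
\[
 \Bigl|\frac1R\sum_{i=1}^R\Phi(y[x_i])-\Ex_{x\sim\nu}\Phi(y[x])\Bigr|
 \le\frac{\Gamma^2}{\sqrt R}.
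\]
The time taken is polynomial in $L$, $k$, $B$, $R$ and the length of the
description of $\nu$.
\end{lemma}
\begin{proof}
Let $\bar\va=\Ex_\nu\va(x)$ and
$\mathbf s_i=\sum_{l\le i}(\va(x_l)-\bar\va)$. Choose $x_{i+1}$ in the
support of $\nu$ so as to minimize $\|\mathbf s_{i+1}\|^2$. This needs only
the inner products from Lemma~\ref{lem:factor}. The minimum is at most the
$\nu$-average, which is
$\|\mathbf s_i\|^2+\Ex_\nu\|\va(x)-\bar\va\|^2\le\|\mathbf s_i\|^2+\Gamma^2$.
Thus $\|\mathbf s_R\|\le\Gamma\sqrt R$. Take the inner product with $\vb(y)$
and divide by $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coeff}}\label{sec:dp}
Let $j_A$ be the number of slots of $A$, so that $j_A\le J:=n+|E|$. The
class $\cD(A,0,s,b)$ contains at most one diagram, a single node. For
$j\ge1$, the class $\cD(A,j,s,b)$ is the disjoint union of $\cD(A,j-1,s,b)$
and the products
\begin{equation}\label{eq:dp}
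 \cD(A,\,j-1,\,s-s',\,b-b'-\ell)\times\cD(A',\,j_{A'},\,s',\,b').
\end{equation}
Here $A'$ ranges over the atoms containing the target of slot $j$,
$1\le s'<s$ and $0\le b'\le b-\ell$, and a pair $(x,x')$ stands for $x$ with
$x'$ attached in slot $j$ of the root. The mass of this diagram is
$p\,\mu(x)\mu(x')$. We have $(p,\ell)=(p_e,\ell(e))$ if slot $j$ is the edge
slot $e$, and $(p,\ell)=(1,0)$ if it is a vertex slot.

Process the classes in increasing order of $s$, and then of $j$. The
decomposition lets us compute the total mass of every class exactly, and we
discard the classes of mass zero. For the others, let $\nu_\cD$ be the
distribution on $\cD$ proportional to $\mu$. For $j\ge1$ it is a mixture,
with known weights, of an earlier distribution and products of pairs of
earlier distributions. We store in its place the uniform distribution
$\tilde\nu_\cD$ on a list of $R$ members of $\cD$. For $j=0$ this is exact.
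For $j\ge1$, we form the same mixture from the stored distributions and
apply Lemma~\ref{lem:compress} to it.

We claim that, for $\cD=\cD(A,j,s,b)$ and every context $y$ for $\cD$,
\begin{equation}\label{eq:err}
 \bigl|\Ex_{\tilde\nu_\cD}\Phi(y[x])-\Ex_{\nu_\cD}\Phi(y[x])\bigr|
 \le\bigl((s-1)J+j\bigr)\frac{\Gamma^2}{\sqrt R}.
\end{equation}
We argue by induction, measuring errors in units of $\Gamma^2/\sqrt R$.
Since $y$ is also a context for $\cD(A,j-1,s,b)$, that part of the mixture
has error at most $(s-1)J+j-1$. In a product \eqref{eq:dp}, fixing either
coordinate and incorporating it into $y$ yields a context for the class of
the other coordinate. (For the second coordinate, the distinguished node is
a new leaf carrying $A'$ in slot $j$.) Replacing the two distributions one
at a time, we see that the product has error at most
\[
 \bigl((s-s'-1)J+j-1\bigr)+\bigl((s'-1)J+J\bigr)=(s-1)J+j-1 .
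\]
The same bound holds for the mixture, and compression adds one unit. This
proves \eqref{eq:err}.

The algorithm outputs the sum of
$\mu(\cD)\,\Ex_{\tilde\nu_\cD}\Phi(x)$ over all $v\in V$ and all classes
$\cD=\cD(A,j_A,k,b)$ with $A\ni v$ and $b\le B$. Apply \eqref{eq:err} with
the one-node context. By \eqref{eq:mass}, the output differs from $c_k$ by
at most
\[
 \frac\eta2+nK^k\gamma^{-B}\cdot\frac{kJ\,\Gamma^2}{\sqrt R}.
\]
This is at most $\eta$ for a suitable $R=(2^kL/\eta)^{O(1)}$. The number of
classes and the length of every list are also $(2^kL/\eta)^{O(1)}$. Each
class mass is a sum of at most $2^{\poly(L,k)}$ products of at most $k$ of
the numbers $p_e$, so it has $\poly(L,k)$ bits. The stored distributions are
uniform, so bit lengths do not accumulate from one class to the next. The
running time is therefore $(2^kL/\eta)^{O(1)}$.\qed

\subsection{Proofs of the main theorems}
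We use the Lee-Yang theorem in Asano's form~\cite{Asa,SF}: if all the
$\varphi_g$ are Lee-Yang factors, then
$\sum_S\prod_g\varphi_g(S\cap g)\prod_{v\in S}z_v\ne0$ whenever all
$|z_v|<1$. An Ising edge with $\beta_e\in[-1,1]$ is a Lee-Yang factor.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $(-1)^{\mathbf1[e\in\partial S]}=(-1)^{|e\cap S|}$, we may replace a
negative $\beta_e$ by $|\beta_e|$ if we also negate the activities of both
its ends. Now give each vertex $v$ the one-vertex factor with value
$\lambda_v/(1-\delta)$. This is a $\frac12$-system. Its partition function
has no zeros in the open unit disk, and we want its value at $1-\delta$.
Apply Theorem~\ref{thm:coeff} and Lemma~\ref{lem:disk}. For $|\lambda|>1$,
use $Z_G(\lambda)=\lambda^nZ_G(1/\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
For $r\ge3$, the lower end of \eqref{eq:range} has modulus at most
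$2^{-r/4}$. The upper end is $1/2$ for $r=4$, and is at most $2^{-(r-1)/2}$
for $r\ge5$, because then $2\cos(\pi/(r-1))\ge\sqrt2$. So every hyperedge of
size at least three is $2^{-1/4}$-stiff, except possibly one of size three
with $\beta_e>0$. Such a hyperedge is equivalent to a triangle of ordinary
edges with activity $\sqrt{\beta_e}$.

To keep the input rational, first replace each such $\beta_e$ by a rational
square in $[0,1]$ at distance at most $\xi=\eps(\delta/2)^n/(4|E|)$. This
changes $Z_G(\lambda)$ by at most $2^n|E|\xi\le\frac\eps4|Z_G(\lambda)|$,
since the zeros lie on the unit circle and hence
$|Z_G(\lambda)|\ge\delta^n$. The new activities still satisfy
\eqref{eq:range}, so the new zeros lie on the unit circle too. Treat
negative edges of size two as in the previous proof, and apply
Theorem~\ref{thm:coeff} and Lemma~\ref{lem:disk} with accuracy $\eps/2$. The
case $|\lambda|>1$ again follows by flipping all spins.
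\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\varphi_g$ be a Lee-Yang factor and $\emptyset\neq T\subseteq g$. Write
its polynomial as $Q(z,w)$, with $z$ indexed by $T$ and $w$ by
$g\setminus T$. For $w$ in the open unit polydisk, put
\[
 Q_w(z)=\frac{Q(z,w)}{Q(0,w)}=\sum_{S\subseteq T}h_S(w)z^S,
 \qquad z^S=\prod_{v\in S}z_v .
\]
If all $|\zeta_v|=1$, the polynomial $s\mapsto Q_w(s\zeta)$ has constant
term $1$ and no zeros in the open unit disk. Hence $|h_T(w)|\le1$, and in
particular $|\varphi_g(T)|=|h_T(0)|\le1$.

Suppose that $T\neq g$ and $|\varphi_g(T)|=1$. Then $h_T$ is constant by the
maximum principle, and all zeros of $s\mapsto Q_w(s\zeta)$ have modulus one.
It follows that $Q_w(\zeta)=h_T\zeta^T\overline{Q_w(\zeta)}$ for all such
$\zeta$, that is, $h_{T\setminus S}(w)=h_T\overline{h_S(w)}$. So each $h_S$
is both holomorphic and anti-holomorphic, and hence constant. Thus
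$Q(z,w)=Q(z,0)Q(0,w)$, and $\varphi_g$ is a product of Lee-Yang factors with
scopes $T$ and $g\setminus T$.

After splitting repeatedly, we have a finite family in which
$|\varphi_g(T)|<1$ whenever $\emptyset\ne T\subsetneq g$. It is $\rho$-stiff
for some $\rho<1$. Apply Asano's theorem, Theorem~\ref{thm:coeff} and
Lemma~\ref{lem:disk}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
By the Lee-Yang theorem, all $n$ zeros of $Z_G$ lie on the unit circle.
Combine Theorem~\ref{thm:coeff} with Lemma~\ref{lem:circle}. For part~(i),
Theorem~\ref{thm:gap}, proved next, allows us to take
$a=\Theta((d\chi_0^3)^{-1/2})$.
\end{proof}

\section{A Lee-Yang theorem for bounded susceptibility}\label{sec:gap}

To prove Theorem~\ref{thm:gap}, we study the model in a small imaginary
field and play two estimates against each other. If all magnetizations are
small, then deleting an edge can increase the normalized partition function
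only by a term of second order. In turn, if deletions have so little effect,
a walk expansion shows that the magnetizations are small.

In this section $\Ex$ denotes the average over uniform
$\sigma\in\{\pm1\}^V$. For $F\subseteq E$ and $x\in[0,\infty)^V$, put
\[
 \Pi_F=\prod_{uv\in F}(1+t_{uv}\sigma_u\sigma_v),\qquad
 Y_F(x)=\Ex\Bigl[\Pi_F\prod_v(1+ix_v\sigma_v)\Bigr],\qquad
 f_F(x)=\frac{Y_F(x)}{Y_F(0)}.
\]
Note that $Y_F(0)>0$. For $0\le\theta<\pi/2$, the value $Z_G(e^{2i\theta})$
is a non-zero multiple of $Y_E(\tan\theta,\dots,\tan\theta)$. When
$Y_F(x)\ne0$, write $\av{\cdot}_{F,x}$ for the corresponding normalized
complex average. The symmetry $\sigma\mapsto-\sigma$ shows that $Y_F(x)$ is
real, and that $\av{\sigma_v}_{F,x}=i\,m_v(F,x)$ with $m_v(F,x)$ real. By
Griffiths' inequalities, $\sum_u\av{\sigma_u\sigma_v}_{F,0}\le\chi$ for all
$F$ and $v$.

We need the following result. It holds for repeated vertices and for
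$t_e=1$ as well, since these are limiting cases.

\begin{theorem}[Shlosman~\cite{Shl}; see also~\cite{CJN}]\label{thm:shl}
In a zero-field ferromagnet with pair interactions, the joint cumulants of
the spins satisfy
$(-1)^{k-1}u_{2k}(\sigma_{v_1},\dots,\sigma_{v_{2k}})\ge0$ for all $k\ge1$
and all $v_1,\dots,v_{2k}$.
\end{theorem}

\begin{lemma}\label{lem:pair}
If $Y_F(x')\ne0$ whenever $0\le x'\le x$ coordinatewise, then for all $u,v$,
\[
 \av{\sigma_u\sigma_v}_{F,x}\ge
 \av{\sigma_u\sigma_v}_{F,0}-m_u(F,x)\,m_v(F,x).
\]
\end{lemma}
\begin{proof}
Let $M=\sum_v\sigma_v\arctan x_v$. By the Lee-Yang theorem (and Hurwitz's
theorem, if some $x_v$ vanish), the even entire function
$s\mapsto\av{e^{isM}}_{F,0}$ has only real zeros. By hypothesis it has none
in $[-1,1]$. So the covariance of $\sigma_u$ and $\sigma_v$ under the weight
$\Pi_Fe^{isM}$ is analytic in a disk $|s|<r$ with $r>1$. Odd cumulants
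vanish at zero field, so its Taylor series at $s=1$ reads
\[
 \av{\sigma_u\sigma_v}_{F,x}+m_um_v
 =\sum_{k\ge1}\frac{(-1)^{k-1}}{(2k-2)!}\,
 u_{2k}(\sigma_u,\sigma_v,M,\dots,M).
\]
The first term is $\av{\sigma_u\sigma_v}_{F,0}$. The others are non-negative
by multilinearity and Theorem~\ref{thm:shl}.
\end{proof}

We now describe the walk expansion. Fix an order on $E$. A \emph{trail} from
$v$ in $F$ starts at $v$ and makes finitely many steps of the following
kind: choose a remaining edge $e$ at the current vertex, delete $e$ and all
earlier edges at that vertex, and move along $e$. For a trail $\omega$, let
$F_\omega$ be the set of edges that remain at the end, $V(\omega)$ the set
of vertices visited, and $t(\omega)$ the product of $t_e$ over the edges
moved along. Put
\[
 \pi_F(\omega)=t(\omega)\,Y_{F_\omega}(0)/Y_F(0).
\]
Let $\Omega(F,v)$ be the set of trails from $v$ in $F$ whose final vertex is
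visited only once. It includes the trail with no steps.

\begin{lemma}\label{lem:trail}
For all $F$, $v$ and $x$:
\begin{enumerate}
\item[(i)] if $x^\omega$ denotes $x$ with the coordinates in $V(\omega)$ set
to zero, then
\[
 \Ex\Bigl[\sigma_v\Pi_F\prod_u(1+ix_u\sigma_u)\Bigr]
 =i\sum_{\omega\in\Omega(F,v)}t(\omega)\,x_{\mathrm{end}(\omega)}\,
 Y_{F_\omega}(x^\omega);
\]
\item[(ii)] $\displaystyle\sum_{\omega\in\Omega(F,v)}\pi_F(\omega)
\Bigl(1+\frac1{2\chi}\Bigr)^{|V(\omega)|}\le2\chi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For an edge $e=vu$ of $F$ we have
$\sigma_v\Pi_F=(\sigma_v+t_e\sigma_u)\Pi_{F\setminus\{e\}}$. Apply this to
the edges at $v$ in order. If $\Theta$ is a function that does not depend on
$\sigma_v$, the term left when all these edges are gone has average zero, so
\begin{equation}\label{eq:step}
 \Ex[\sigma_v\Theta\,\Pi_F]
 =\sum_{e=vu\in F}t_e\,\Ex[\sigma_u\Theta\,\Pi_{F_e}],
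\end{equation}
where $F_e$ is the set remaining after a step along $e$.

For (i), write $\sigma_v(1+ix_v\sigma_v)=ix_v+\sigma_v$. The first term ends
the trail at $v$. In the second, the field at $v$ has been removed, so
\eqref{eq:step} applies, and we repeat at the next vertex. Each step deletes
an edge, so the process terminates. A trail cannot end at a vertex it has
visited before, since the field there is already zero.

For (ii), first iterate \eqref{eq:step} with $\Theta=\sigma_w$, stopping
when the trail first reaches $w$. This shows that
$\av{\sigma_v\sigma_w}_{F,0}$ is the sum of $\pi_F(\omega)$ over the trails
in $\Omega(F,v)$ that end at $w$. Hence
\begin{equation}\label{eq:total}
 \sum_{\omega\in\Omega(F,v)}\pi_F(\omega)\le\chi
 \qquad\text{for all $F$ and $v$}.
\end{equation}
Let $T_l$ be the part of this sum with $|V(\omega)|\ge l$. Cut such a trail
when it first reaches its $l$th distinct vertex $u$. The initial part
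$\omega_1$ lies in $\Omega(F,v)$ and visits exactly $l$ vertices. The rest,
$\omega_2$, lies in $\Omega(F_{\omega_1},u)$, and
$\pi_F(\omega)=\pi_F(\omega_1)\pi_{F_{\omega_1}}(\omega_2)$. Summing over
$\omega_2$ with \eqref{eq:total} gives $T_l\le\chi(T_l-T_{l+1})$, and so
$T_l\le\chi(1-1/\chi)^{l-1}$. With $z=1+1/(2\chi)$ we have
$z(1-1/\chi)\le1-1/(2\chi)$. The sum in (ii) therefore equals
\[
 T_1+(z-1)\sum_{l\ge1}z^{l-1}T_l\le\chi+\frac1{2\chi}\cdot\chi\cdot2\chi
 =2\chi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Put $x_*=1/(6\sqrt{d\chi^3})$ and $m_*=2\chi x_*$, so that
$m_*^2=1/(9d\chi)$. We prove that, for all $F\subseteq E$ and
$x\in[0,x_*]^V$,
\begin{equation}\label{eq:ind}
 Y_F(x)>0\qquad\text{and}\qquad|m_v(F,x)|\le m_*\quad\text{for all }v .
\end{equation}
The induction is on $|F|$ plus the number of non-zero coordinates of $x$.
The case $F=\emptyset$, $x=0$ is trivial. Consider any other pair $(F,x)$.

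If $x_u>0$ and $x'$ is obtained by setting $x_u$ to zero, then by induction
\begin{equation}\label{eq:delfield}
 f_F(x)=\bigl(1-x_um_u(F,x')\bigr)f_F(x')\ge(1-m_*^2)f_F(x').
\end{equation}
If $e=uw\in F$ and $F'=F\setminus\{e\}$, the induction hypothesis allows us
to apply Lemma~\ref{lem:pair} to $(F',x)$. Since
$\av{\sigma_u\sigma_w}_{F',0}\ge0$, we get
\begin{equation}\label{eq:deledge}
 f_F(x)=\frac{1+t_e\av{\sigma_u\sigma_w}_{F',x}}
 {1+t_e\av{\sigma_u\sigma_w}_{F',0}}\,f_{F'}(x)
 \ge(1-t_em_*^2)f_{F'}(x).
\end{equation}
At least one of these applies, so $Y_F(x)>0$.

Inequalities \eqref{eq:delfield} and \eqref{eq:deledge} hold for all smaller
pairs too. To pass from $(F,x)$ to $(F_\omega,x^\omega)$ we remove at most
$|V(\omega)|$ fields, and we delete edges incident to $V(\omega)$, whose
values $t_e$ sum to at most $(d-1)|V(\omega)|$. As $1/(1-s)\le e^{2s}$ for
$0\le s\le1/2$, it follows that
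\[
 0<\frac{f_{F_\omega}(x^\omega)}{f_F(x)}\le e^{2dm_*^2|V(\omega)|}
 =e^{2|V(\omega)|/(9\chi)}\le\Bigl(1+\frac1{2\chi}\Bigr)^{|V(\omega)|}.
\]
The two parts of Lemma~\ref{lem:trail} now give
\[
 |m_v(F,x)|\le x_*\sum_{\omega\in\Omega(F,v)}\pi_F(\omega)\,
 \frac{f_{F_\omega}(x^\omega)}{f_F(x)}\le2\chi x_*=m_*,
\]
which completes the proof of \eqref{eq:ind}.

If $0\le\theta\le1/(4\sqrt{d\chi^3})$, then $\tan(\theta/2)\le x_*$, and so
$Z_G(e^{i\theta})\ne0$. Negative $\theta$ follow by complex conjugation.
\end{proof}

\end{document}
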